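\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tp}{{\mathrm{top}}}

\title{$R$-equivalence and real components}
\author{Claude}
\date{Autonomous unpublished manuscript}

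\begin{document}

\begin{abstract}
Let $X$ be a smooth complete intersection over a number field $k$, of dimension large in terms of its multidegree. We prove that two points of $X(k)$ can be joined by a chain of rational curves over $k$ if and only if they lie in the same connected component at every real place. Thus $X(k)/R$ is finite and $R$-equivalence satisfies the local-global principle. This answers the finiteness question for $R$-equivalence for these varieties, in all degrees and over all number fields. When $X$ has a rational point, we also compute its Chow group of zero-cycles.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field, let $V=k^n$, and let
$$X=(F_1=\ldots=F_s=0)\subset \P^{n-1}$$
be a smooth complete intersection, where $F_i$ is a form of degree $d_i$ and $2\le d_i\le d$. Thus the differentials of the $F_i$ are linearly independent at each nonzero point of the affine cone $\widehat X$ over $X$.

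\begin{definition}
Let $K$ be an extension of $k$. Two points of $X(K)$ are {\it directly linked} if they are the images of $0$ and $\infty$ under a $K$-morphism $\P^1\to X$. The equivalence relation generated by direct links is Manin's {\it $R$-equivalence} \cite{Manin}. We write $X(K)/R$ for the set of classes.
\end{definition}

A basic open question is whether the set of $R$-equivalence classes is finite for a smooth projective rationally connected variety over a number field. The same question is asked for the group $A_0$ of zero-cycles of degree zero modulo rational equivalence (see the survey \cite{CT}). Over a local field of characteristic zero, Koll\'ar \cite{Kollar-local} proved that there are finitely many classes, and that over $\R$ they are the connected components. Koll\'ar and Szab\'o \cite{KS} showed that there is only one class over almost every completion of a number field. Over the number field itself, finiteness is known for varieties with additional structure, such as reductive groups \cite{Gille} and intersections of two quadrics in sufficiently many variables \cite{CTSSD}. We are not aware of a finiteness theorem covering smooth hypersurfaces of a given degree $d\ge 4$ over $\Q$, however large the dimension. Large dimension does not suffice over an arbitrary field: there are smooth quartics of arbitrarily large dimension over $\Q(t)$ with infinitely many classes \cite{Kollar-spec}.

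Our main result determines $X(k)/R$ when $n$ is large.

\begin{theorem}\label{main-thm}
There is a constant $N(s,d)$, independent of $k$, such that the following holds for $n\ge N(s,d)$.

\noindent
(i) The natural map
$$X(k)/R\to \prod_{v\ \mathrm{real}}\pi_0(X(k_v))$$
is a bijection. In particular, $X(k)/R$ is finite.

\noindent
(ii) The map $X(k)/R\to\prod_v X(k_v)/R$, where $v$ runs over all places of $k$, is a bijection.
\end{theorem}

The constant is given in \eqref{N-eq} and is at most $(2s)^{2^{O(d^2)}}$. Its size comes from the known bounds for $p$-adic zeros of forms.

For totally imaginary $k$ the theorem says that there is a single class. This case is easy. By the theorems of Brauer \cite{Brauer} and Peck \cite{Peck}, any two points are joined by a pair of lines in $X$ (see \cite{Madore} for $R$-triviality of cubics over $p$-adic fields). The difficulty lies in the real places. For even $d$, the hypersurface $x_1^d+\ldots+x_{n-1}^d=x_0^d$ contains no real line. In general, $X(k_v)$ can be disconnected and its components can be long and thin, while the circle method only handles a bounded number of equations.

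We will show that rational points which are close at all real places are joined by two rational curves of degree at most $4d$. The equations for such a pair of curves are Taylor coefficients of the $F_i$ at the two points. We solve the first few of them explicitly and apply the circle method, in the form due to Frei and Madritsch \cite{FM}, to the others.

The hypothesis can also be expressed in terms of the degree alone.

\begin{cor}\label{degree-cor}
The conclusions of Theorem \ref{main-thm} hold for every smooth geometrically connected projective variety $X\subset\P^{n-1}$ over a number field whose dimension is sufficiently large in terms of $\deg X$.
\end{cor}

Our second result is about zero-cycles. For a real place $v$, we can count modulo $2$ the real points of a zero-cycle on each component of $X(k_v)$. A rational function on a smooth projective real curve has an even number of zeros and poles on each circle, so this gives a homomorphism
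$$\cl:\CH_0(X)\to\bigoplus_{v\ \mathrm{real}}H_0(X(k_v),\Z/2)$$
(see \cite{CTI}, where the Chow group over $\R$ is computed in these terms).

\begin{theorem}\label{chow-thm}
Assume that $n\ge N(s,d)$ and $X(k)\neq\emptyset$. Then $\cl$ induces an isomorphism
$$A_0(X)\simeq\bigoplus_{v\ \mathrm{real}}\widetilde H_0(X(k_v),\Z/2).$$
In particular, $A_0(X)$ is finite and $\CH_0(X)$ is finitely generated.
\end{theorem}

\section{Zeros of weighted forms}

\subsection{Critical loci}

All fields below have characteristic zero, and dimensions are computed over an algebraic closure. For a polynomial $f$ on an affine space, let $\Crit(f)$ be the locus where $df=0$, and let $c(f)$ be its codimension (with $c(f)=\infty$ if the locus is empty). We write $f^{\tp}$ for the homogeneous component of $f$ of highest degree. A common zero of several polynomials is called {\it nonsingular} if their differentials at this point are linearly independent.

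The following facts are standard (for part (i), see e.g.\ \cite{KLP}).

\begin{lemma}\label{crit-lem}
(i) If $f$ and $g$ are forms of the same degree $\ge 2$, then $c(f+g)\le c(f)+c(g)$. If $g$ and $h$ are forms of positive degree, then $c(gh)\le 2$.

\noindent
(ii) If $f$ is a form of degree $\ge 2$ and $U$ is a linear subspace of codimension $m$, then
$$c(f)-2m\le c(f|_U)\le c(f).$$

\noindent
(iii) If $f$ is a polynomial of degree $\ge 2$, then $c(f)\ge c(f^{\tp})$.
\end{lemma}

\begin{proof}
(i) The locus $\Crit(f+g)$ contains the intersection of the cones $\Crit(f)$ and $\Crit(g)$. The locus $\Crit(gh)$ contains $(g=h=0)$.

\noindent
(ii) The second inequality holds because $\Crit(f)\cap U\subset\Crit(f|_U)$. For the first one, choose a linear projection $p$ onto $U$ and linear forms $\ell_1,\ldots,\ell_m$ defining $U$. Then $f=f|_U\circ p+\sum_i\ell_ih_i$ for some forms $h_i$, and we apply (i).

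\noindent
(iii) If $\Crit(f)$ has dimension $q>0$, then its points at infinity define a cone of dimension $q$ on which all partial derivatives of $f^{\tp}$ vanish. If $\Crit(f)$ is finite or empty, there is nothing to prove.
\end{proof}

\subsection{Monomial substitution}

Suppose the coordinates $u_1,\ldots,u_M$ on $\A^M$ have positive integer weights $w_1,\ldots,w_M$. Consider the map
$$\sigma:\prod_{a=1}^M\A^{w_a}\to\A^M,\qquad u_a=\sigma_a(y_a):=y_{a,1}\cdots y_{a,w_a}.$$
If $f$ is weighted homogeneous of weight $j$, then $f\circ\sigma$ is an ordinary form of degree $j$. The degree of $f$ and the form $f^{\tp}$ will always refer to the standard grading, not to the weights.

\begin{lemma}\label{subst-lem}
For every polynomial $f$ on $\A^M$ of degree $\ge 2$, one has $c(f\circ\sigma)\ge c(f^{\tp})$.
\end{lemma}

\begin{proof}
The locus $Z_a=\Crit(\sigma_a)$ is empty if $w_a=1$. Otherwise it has pure codimension $2$, and $\sigma_a$ vanishes on it. For $I\subset[1,M]$, let $Y_I$ be the set of $y$ such that $y_a\in Z_a$ exactly for $a\in I$. We bound the codimension of $\Crit(f\circ\sigma)\cap Y_I$ for each nonempty $Y_I$. Since $Y_I$ has codimension $2|I|$, we may assume that $2|I|<c(f^{\tp})$.

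The map $\sigma$ sends $Y_I$ to the subspace $U_I=(u_a=0,\ a\in I)$, with fibers of dimension $\dim Y_I-\dim U_I$. By the chain rule, it sends $\Crit(f\circ\sigma)\cap Y_I$ into $\Crit(f|_{U_I})$. By Lemma \ref{crit-lem}(ii), we have $c(f^{\tp}|_{U_I})\ge c(f^{\tp})-2|I|>0$. Hence $f^{\tp}|_{U_I}$ is nonzero, so it is the top component of $f|_{U_I}$. By Lemma \ref{crit-lem}(iii), the codimension in question is at least
$$2|I|+c(f|_{U_I})\ge c(f^{\tp}).\qedhere$$
\end{proof}

\subsection{Local and global solubility}

We use two results from the literature. The first is Brauer's theorem \cite{Brauer}. The bound does not depend on the field, because Birch's bound for diagonal forms \cite{Birch-diag} does not.

\begin{theorem}\label{brauer-thm}
There is a constant $B=B(r,\Delta)$ with the following property. Let $K$ be $\C$ or a finite extension of some $\Q_p$. Then any system of at most $r$ forms over $K$, of positive degrees $\le\Delta$, in more than $B$ variables, has a nontrivial zero over $K$.
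\end{theorem}

The second is due to Frei and Madritsch \cite{FM}, who extended the work of Birch \cite{Birch}, Skinner \cite{Skinner}, and Browning and Heath-Brown \cite{BHB}.

\begin{theorem}\label{FM-thm}
There is a constant $A=A(r,\Delta)$ with the following property. Let $(G_i)$ be a system of at most $r$ forms over a number field $k$, with degrees in $[2,\Delta]$. Assume that $c(G)\ge A$ for each nontrivial $\overline k$-linear combination $G$ of forms $G_i$ of the same degree. Assume also that the system has a nonsingular zero $y_v$ over $k_v$ for every place $v$. Then it has zeros over $k$ which are arbitrarily close to $y_v$ at all archimedean places simultaneously.
\end{theorem}

This is the following special case of the asymptotic formula of \cite{FM}. Our hypothesis implies that, in each degree, the locus where the Jacobian matrix of the forms of that degree drops rank has codimension at least $A-r+1$. For $A$ of order $r^2\Delta^22^{\Delta}$, the formula then counts the integral zeros in the dilates $P\mathcal B$ of a box $\mathcal B$. After rescaling, we take for $\mathcal B$ a small box around $(y_v)_{v|\infty}$. The nonsingular local zeros make the singular series and the singular integral positive, and it remains to divide a zero in $P\mathcal B$ by the integer $P$.

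Let us set
$$\rho(r,\Delta):=\max(A(r,\Delta),\,B(r,\Delta)+r).$$
We say that a system $(f_i)$ of at most $r$ weighted homogeneous polynomials, with weights in $[2,\Delta]$, is {\it $(r,\Delta)$-regular} if
$$c(f\circ\sigma)\ge\rho(r,\Delta)$$
for each nontrivial linear combination $f$, over the algebraic closure, of polynomials $f_i$ of the same weight.

\begin{prop}\label{weighted-prop}
(i) An $(r,\Delta)$-regular system over $\C$, or over a finite extension of $\Q_p$, has a nonsingular zero over that field.

\noindent
(ii) Suppose an $(r,\Delta)$-regular system over a number field $k$ has a nonsingular zero $u_v$ over $k_v$ for each real place $v$. Then it has a nonsingular zero over $k$, which can be taken arbitrarily close to all the $u_v$.
\end{prop}

\begin{proof}
Set $G_i=f_i\circ\sigma$. By the chain rule, $\sigma$ maps nonsingular zeros of $(G_i)$ to nonsingular zeros of $(f_i)$.

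\noindent
(i) Let $\Sigma$ be the cone on which the differentials $dG_i$ are linearly dependent. It is the union of the loci $\Crit(\sum\alpha_iG_i)$, where $\alpha$ runs over a projective space of dimension at most $r-1$. By Lemma \ref{crit-lem}(iii), each of these loci has codimension at least $B+r$. Hence $\Sigma$ has codimension at least $B+1$. Since the field is infinite, there is a linear subspace of dimension $B+1$ defined over it which meets $\Sigma$ only at the origin. By Theorem \ref{brauer-thm}, this subspace contains a nontrivial zero of $(G_i)$, and this zero is nonsingular.

\noindent
(ii) We have just seen that $(G_i)$ has nonsingular zeros at the finite and complex places. At a real place, we lift $u_v=(u_a)$ to the point $y_v$ with components $(u_a,1,\ldots,1)$. The map $\sigma$ is a submersion at $y_v$, so $y_v$ is a nonsingular zero of $(G_i)$. Now we apply Theorem \ref{FM-thm}. A zero sufficiently close to a nonsingular archimedean zero is itself nonsingular.
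\end{proof}

From now on we assume that $n\ge N(s,d)$, where
\begin{equation}\label{N-eq}
N(s,d):=8sd+\rho(r,\Delta),\qquad r:=8sd^2,\quad \Delta:=4d^2.
\end{equation}
Wooley's version of Brauer's argument \cite{Wooley} gives $B(r,\Delta)\le(2r)^{2^{O(\Delta)}}$, which yields the estimate stated in the introduction.

\section{Chains of rational curves}

\subsection{Equations of a chain}

First, we note that every nontrivial linear combination $F$ of forms $F_i$ of the same degree satisfies
\begin{equation}\label{cF-eq}
c(F)\ge n-s.
\end{equation}
Indeed, otherwise the cone $\Crit(F)$ would meet $\widehat X$ at a nonzero point, and the differentials of the $F_i$ would be dependent there.

Let $K$ be an extension of $k$, let $x,x'\in\widehat X(K)$ be nonzero, and let $e\ge d$. We consider pairs of vector-valued polynomials
$$\ga(t)=x+\sum_{l=1}^e\ga_lt^l,\qquad \ga'(t)=x'+\sum_{l=1}^e\ga'_lt^l,\qquad\text{with }\ \ga_e=\ga'_e.$$
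They form an affine space of dimension $(2e-1)n$. We give the coordinates of $\ga_l$ and $\ga'_l$ weight $l$. Writing $[t^j]$ for the coefficient of $t^j$, we set
$$E_{i,j}=[t^j]F_i(\ga(t))\quad(1\le j\le d_ie),\qquad E'_{i,j}=[t^j]F_i(\ga'(t))\quad(1\le j<d_ie).$$
These polynomials are weighted homogeneous of weight $j$. The omitted coefficient $[t^{d_ie}]F_i(\ga')$ is equal to $E_{i,d_ie}=F_i(\ga_e)$.

We denote by $\Ch_e(x,x')$ the system of all the $E_{i,j}$ and $E'_{i,j}$. At a nonsingular zero of this system one has $\ga_e\neq0$, since $d_i\ge2$. Thus a nonsingular zero over $K$ links both $[x]$ and $[x']$ directly to $[\ga_e]$, so that $[x]$ and $[x']$ are $R$-equivalent over $K$.

\begin{prop}\label{chain-prop}
Assume that $d\le e\le 4d$.

\noindent
(i) If $K$ is $\C$ or a finite extension of $\Q_p$, then $\Ch_e(x,x')$ has a nonsingular zero over $K$.

\noindent
(ii) If $K=k$ and $\Ch_e(x,x')$ has a nonsingular zero over $k_v$ for each real place $v$, then it has a nonsingular zero over $k$.
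\end{prop}

\begin{proof}
We will reduce the system to an $(r,\Delta)$-regular one, so that both assertions follow from Proposition \ref{weighted-prop}.

\medskip

\noindent
{\bf Step 1. Solving the equations of small weight.}
For $j<d$ we have
$$E_{i,j}=dF_i|_x(\ga_j)+(\text{a polynomial in }\ga_1,\ldots,\ga_{j-1}),$$
and similarly for $E'_{i,j}$. Since $X$ is smooth at $[x]$ and $[x']$, and since $d\le e$, the
$$m:=2s(d-1)$$
linear forms $dF_i|_x(\ga_j)$ and $dF_i|_{x'}(\ga'_j)$ with $j<d$ are linearly independent. We denote them by $a=(a_1,\ldots,a_m)$ and complete them to a system of linear coordinates $(a,u)$, each having a definite weight.

The equations of weight $<d$ are triangular in $a$. Hence they have independent differentials and define a graph $a=\phi(u)$, where $\phi_\nu$ is a weighted homogeneous polynomial of the same weight as $a_\nu$. Substituting $a=\phi(u)$ into the other equations, we get a system $(f_\lambda(u))$ of at most $2sde\le r$ weighted homogeneous polynomials, with weights in $[d,de]\subset[2,\Delta]$. Its nonsingular zeros correspond bijectively to those of $\Ch_e(x,x')$, over any extension of $K$.

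\medskip

\noindent
{\bf Step 2. The top components of the other equations.}
Fix $j\ge d$ and a nontrivial combination
$$E=\sum_i\alpha_iE_{i,j}+\sum_i\alpha'_iE'_{i,j}.$$
We claim that $\deg E\ge2$ and
\begin{equation}\label{top-eq}
c(E^{\tp})\ge n-s.
\end{equation}
Let $\delta$ be the largest $d_i$ for which $\alpha_i$ or $\alpha'_i$ is nonzero, so that $\delta\le j\le\delta e$. Set $F=\sum_{d_i=\delta}\alpha_iF_i$ and $F'=\sum_{d_i=\delta}\alpha'_iF_i$. Then $\deg E\le\delta$, and the component of $E$ of degree $\delta$ is
$$Q=[t^j]F(\ga(t)-x)+[t^j]F'(\ga'(t)-x').$$

If $j=\delta e$, then there are no equations $E'_{i,j}$ with $d_i=\delta$. Hence $Q=F(\ga_e)$, and \eqref{cF-eq} gives $c(Q)\ge n-s$.

If $j<\delta e$, we may assume by symmetry that the combination $F$ is nontrivial. Write $j=\delta q+b$, where $0\le b<\delta$ and $1\le q<e$. We restrict $Q$ to the copy of $V$ on which $\ga_q=\ga_{q+1}=w$, all other $\ga_l$ vanish, and $\ga'_l=0$ for $l<e$. There we have
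$$\ga(t)-x=t^q(1+t)w,\qquad \ga'(t)-x'=t^e\ga_e.$$
The second term of $Q$ therefore vanishes, and the restriction is $\binom{\delta}{b}F(w)$. Lemma \ref{crit-lem}(ii) and \eqref{cF-eq} again give $c(Q)\ge n-s$.

In both cases $Q\neq0$, so $Q=E^{\tp}$ and the claim follows.

\medskip

\noindent
{\bf Step 3. Regularity.}
A nontrivial combination of polynomials $f_\lambda$ of weight $j$ has the form $f(u)=E(\phi(u),u)$, with $E$ as in Step 2. We compare it with $f_0(u)=E(0,u)$.

By \eqref{top-eq} and Lemma \ref{crit-lem}(ii), we have $c(E^{\tp}|_{a=0})\ge n-s-2m>0$. Hence $E^{\tp}|_{a=0}=f_0^{\tp}$, and Lemma \ref{subst-lem} gives
$$c(f_0\circ\sigma)\ge n-s-2m.$$
On the other hand, $f-f_0=\sum_{\nu=1}^m\phi_\nu\psi_\nu$ for some weighted homogeneous $\psi_\nu$. Since $\phi_\nu$ has weight in $[1,d-1]$ and $j\ge d$, both factors in each term have positive weight. Applying Lemma \ref{crit-lem}(i) after composing with $\sigma$, we get
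$$c(f\circ\sigma)\ge n-s-4m\ge n-8sd\ge\rho(r,\Delta).\qedhere$$
\end{proof}

\subsection{Smoothing conics}

In this subsection we fix an embedding of $k$ into $\C$. By a {\it curve of degree $e$} we mean a $V_{\C}$-valued polynomial $\ga(t)$ of degree $\le e$ such that $F_i(\ga)=0$ for all $i$. For $m=1,2$ and $e\ge2$, consider the linear map
$$J^m_\ga:\C[t]_{\le e-m}\otimes V_{\C}\to\bigoplus_i\C[t]_{\le d_ie-m},\qquad \eta\mapsto(dF_i|_\ga(\eta))_i.$$
We call $\ga$ {\it very free} if $J^2_\ga$ is surjective. In this case $J^1_\ga$ is also surjective, because the map commutes with multiplication by $t$.

We need an explicit case of the usual smoothing of unobstructed nodal curves. Let $K$ be $\R$ or $\C$, and assume that it contains the image of $k$. Let $q_\eps=q_0+\eps q_1$ be a pencil of ternary quadratic forms over $K$, with $q_0\neq0$. For a set $S\subset\P^2(\C)$ of at most two base points of the pencil, let $H_m(\eps,S)$ be the space of complex ternary forms of degree $m$ vanishing on $S$, modulo multiples of $q_\eps$. For $m\ge1$ and small $\eps$, these spaces form a vector bundle of rank $2m+1-|S|$.

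Let $\Gamma$ be a vector-valued ternary form of degree $e$ such that $q_\eps$ divides all $F_i(\Gamma)$. We call $\Gamma$ a {\it solution on $q_\eps$}. We say that it is {\it unobstructed relative to $S$} if the map
$$H_e(\eps,S)\otimes V_{\C}\to\bigoplus_iH_{d_ie}(\eps,S),\qquad\eta\mapsto(dF_i|_\Gamma(\eta))_i$$
is surjective.

If $q_\eps$ is nondegenerate, then a quadratic parametrization of the conic turns $\Gamma$ into a curve $\ga$ of degree $2e$. For $|S|=2$, it identifies $H_m(\eps,S)$ with the binary forms of degree $2m$ divisible by a fixed quadratic form. Dividing by this form, we see that $\Gamma$ is unobstructed relative to $S$ if and only if $\ga$ is very free.

\begin{lemma}\label{smoothing-lem}
Let $\Gamma_0$ be a solution on $q_0$ over $K$ which is unobstructed relative to $S$ and relative to $S'$. Assume that $S$ consists of $K$-points. Then for all small $\eps\in K$ there is a solution $\Gamma_\eps$ on $q_\eps$ over $K$ which agrees with $\Gamma_0$ on $S$ and is unobstructed relative to $S'$.
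\end{lemma}

\begin{proof}
Let $\eta$ run over the vector-valued forms of degree $e$ over $K$ that vanish on $S$. The map
$$(\eps,\eta)\mapsto(F_i(\Gamma_0+\eta)\bmod q_\eps)_i$$
takes values in the $K$-points of the bundle $\bigoplus_iH_{d_ie}(\eps,S)$. It vanishes at $(0,0)$, and its derivative in $\eta$ is surjective there. The implicit function theorem gives solutions $\Gamma_\eps=\Gamma_0+\eta(\eps)$ with $\eta(\eps)\to0$. Being unobstructed relative to $S'$ is an open condition.
\end{proof}

\subsection{Real chains}

The next proposition uses Koll\'ar's idea of smoothing a union of conjugate curves \cite{Kollar-local}. For us the point is that the resulting degree depends only on $d$.

\begin{prop}\label{real-prop}
Fix an embedding $k\subset\R$ and a nonzero $z\in\widehat X(\R)$. For all $x,x'\in\widehat X(\R)$ sufficiently close to $z$, the system $\Ch_{4d}(x,x')$ has a nonsingular real zero.
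\end{prop}

\begin{proof}
{\bf Step 1. A complex curve through $z$.}
By Proposition \ref{chain-prop}(i), the system $\Ch_d(z,z)$ has a nonsingular complex zero $(\ga,\ga')$. In coordinates $(T_0,T_1,T_2)$, take
$$q_\eps=T_0T_1-\eps T_2^2,\qquad S=S'=\{(1:0:0),(0:1:0)\}.$$
Setting $\ga_0=\ga'_0=z$, we define
$$\Gamma_0=\ga_dT_2^d+\sum_{l=0}^{d-1}\left(\ga_lT_0^{d-l}+\ga'_lT_1^{d-l}\right)T_2^l.$$
The coefficients of $F_i(\Gamma_0)$ modulo $T_0T_1$ are $F_i(z)=0$ (twice) and the values of the $E_{i,j}$ and $E'_{i,j}$. Hence $\Gamma_0$ is a solution on $q_0$, and the nonsingularity of $(\ga,\ga')$ says precisely that it is unobstructed relative to $S$.

We apply Lemma \ref{smoothing-lem} over $\C$ and parametrize the conic $q_\eps=0$, for small $\eps\neq0$, by $(1,\eps t^2,t)$. This gives a very free complex curve $\beta$ of degree $2d$ with $\beta(0)=z$.

\medskip

\noindent
{\bf Step 2. A real curve through $z$.}
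Now take
$$q_\eps=T_0^2+T_1^2-\eps T_0T_2,\qquad S=\{(0:0:1)\},\qquad S'=S\cup\{(1:\sqrt{-1}:0)\}.$$
The conic $q_0=0$ consists of two conjugate lines, parametrized by $(t,\pm\sqrt{-1}\,t,1)$. A form modulo $q_0$ is the same as a pair of forms on these lines which agree at their common point.

Since $z$ is real, the pair $(\beta,\overline\beta)$ defines a solution $\Gamma_0$ of degree $2d$ on $q_0$. It is invariant under conjugation, so we can take it to be real. The map that tests unobstructedness is $J^1_\beta\oplus J^1_{\overline\beta}$ for $S$ and $J^2_\beta\oplus J^1_{\overline\beta}$ for $S'$. Both are surjective.

We apply Lemma \ref{smoothing-lem} over $\R$ and parametrize the conic $q_\eps=0$, for small $\eps\ne0$, by $(\eps t^2,\eps t,1+t^2)$. This gives a very free real curve $\theta$ of degree $4d$ with $\theta(0)=z$.

\medskip

\noindent
{\bf Step 3. Moving the end points.}
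Set $e=4d$. We claim that $(\theta,\theta)$ is a nonsingular zero of $\Ch_e(z,z)$. The differential of the system sends $(\eta,\eta')$ to $(dF|_\theta(\eta),dF|_\theta(\eta'))$, where $dF=(dF_i)_i$. Here $\eta$ and $\eta'$ vanish at $t=0$ and have the same coefficient of $t^e$. The target consists of the pairs $(h,h')$ such that $h_i$ and $h'_i$ have degree $\le d_ie$, vanish at $t=0$, and have the same coefficient of $t^{d_ie}$.

Given such a pair, the surjectivity of $J^1_\theta$ gives $\eta$ with $\eta(0)=0$ and $dF|_\theta(\eta)=h$. The surjectivity of $J^2_\theta$ gives $\xi$ of degree $\le e-1$ with $\xi(0)=0$ and $dF|_\theta(\xi)=h'-h$. Then $(\eta,\eta+\xi)$ maps to $(h,h')$, which proves the claim.

The equations of $\Ch_e(x,x')$ depend polynomially on $x$ and $x'$, so the proposition follows from the implicit function theorem.
\end{proof}

\subsection{Proof of Theorem \ref{main-thm}} \hfill

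Let us set $X_\infty=\prod_{v\ \mathrm{real}}X(k_v)$, which is a single point if $k$ is totally imaginary. Since $\P^1(\R)$ is connected, the map $X(k)/R\to\pi_0(X_\infty)$ is well defined.

\medskip

\noindent
{\bf Step 1. Density.}
By \eqref{cF-eq}, the system $(F_i)$, with all coordinates of weight $1$, is $(r,\Delta)$-regular. Proposition \ref{weighted-prop}(ii) shows that the image of $X(k)$ is dense in $X_\infty$. In particular, our map is surjective.

\medskip

\noindent
{\bf Step 2. Nearby rational points are equivalent.}
Let $\zeta=(\zeta_v)\in X_\infty$. Choose a linear form $\ell$ over $k$ which vanishes at none of the $\zeta_v$, and represent the points near $\zeta_v$ by vectors on which $\ell=1$. By Proposition \ref{real-prop}, there is an open neighborhood $\Omega_\zeta$ of $\zeta$ with the following property: for any two points $[x],[x']\in X(k)$ with images in $\Omega_\zeta$, the system $\Ch_{4d}(x,x')$ has a nonsingular zero at each real place. By Proposition \ref{chain-prop}(ii), it has one over $k$. Hence $[x]$ and $[x']$ are $R$-equivalent. (If $k$ has no real places, we apply Proposition \ref{chain-prop}(ii) directly to arbitrary representatives.)

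\medskip

\noindent
{\bf Step 3. Proof of (i).}
By Steps 1 and 2, the rational points in $\Omega_\zeta$ determine a class $\kappa(\zeta)\in X(k)/R$. If $\Omega_\zeta$ and $\Omega_{\zeta'}$ meet, then their intersection contains a rational point, so $\kappa(\zeta)=\kappa(\zeta')$. Thus $\kappa$ is locally constant, and hence constant on each component of $X_\infty$. At the image of a rational point, $\kappa$ equals the class of that point. This proves injectivity.

\medskip

\noindent
{\bf Step 4. Proof of (ii).}
If $v$ is finite or complex, then $X(k_v)$ is nonempty by Proposition \ref{weighted-prop}(i), and it forms a single class by Proposition \ref{chain-prop}(i). If $v$ is real, then the classes in $X(k_v)$ are open by Proposition \ref{real-prop}, and each is contained in a component. Hence they are the components, and (ii) follows from (i).
\qed

\medskip

\begin{proof}[Proof of Corollary \ref{degree-cor}]
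The case of a linear space is clear. Otherwise, we replace $\P^{n-1}$ by the linear span of $X$, so that the codimension $s$ of $X$ satisfies $1\le s<\deg X$. By \cite[Cor.\ 3]{BEL}, a smooth complex variety of codimension $s$ in $\P^{n-1}$ of degree at most $(n-1)/(2s)$ is a complete intersection. The number and degrees of the minimal generators of a homogeneous ideal do not change under field extensions. Hence, for $\dim X$ large, $X$ is a complete intersection over $k$ of forms with degrees in $[2,\deg X]$, and Theorem \ref{main-thm} applies.
\end{proof}

\section{Zero-cycles}

\subsection{Removing real points}

Let us call a closed point {\it imaginary} if its residue field has no real embedding. The following lemma is a version over number fields of results of Witt \cite{Witt} and of Colliot-Th\'el\`ene and Ischebeck \cite{CTI} over $\R$.

\begin{lemma}\label{moving-lem}
Every zero-cycle $z$ on $X$ with $\cl(z)=0$ is rationally equivalent to a cycle supported on imaginary points.
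\end{lemma}

\begin{proof}
We may assume that $z\neq0$ and that its support $S$ contains no imaginary points. The affine open set $U=X\setminus(\sum x_i^2=0)$ contains $S$, and its real points form the compact manifold $M=\bigsqcup_{v\ \mathrm{real}}X(k_v)$. Let $S_\R\subset M$ be the set of real points of $S$, and let $I\subset k[U]$ be the ideal of $S$.

\medskip

\noindent
{\bf Step 1. Approximation.}
We claim that every smooth function $\varphi$ on $M$ which vanishes on $S_\R$ is a $C^1$-limit of elements of $I$. Since $k$ is dense in $\prod_{v\ \mathrm{real}}k_v$, it suffices to approximate $\varphi$ on each $X(k_v)$ by elements of $I\otimes_kk_v$.

Let $g\in k_v[U]$ be the sum of squares of a set of generators for the ideal of the nonreal points of $S_{k_v}$. Then $g$ is positive on $X(k_v)$. By the Weierstrass theorem, we can approximate $\varphi/g$ in the $C^1$-norm by a regular function. After a small correction by interpolation, this function vanishes at the real points of $S_{k_v}$. Its product with $g$ is the required element of $I\otimes_kk_v$.

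\medskip

\noindent
{\bf Step 2. A curve through $S$.}
In each component of $M$ which meets $S_\R$, choose a smoothly embedded compact arc whose interior contains all points of $S_\R$ in that component. The arc has a tubular neighborhood of the form $[0,1]\times D$, where $D$ is a closed ball of dimension $\dim X-1$. By Step 1, we can approximate the projections to $D$ simultaneously by a tuple $h$ of $\dim X-1$ elements of $I$. If the approximation is close enough, then the zero set of $h$ in each tube is again an arc, and $h$ is a submersion along it. This arc contains the same points of $S_\R$, because $h$ vanishes on $S$.

The scheme $(h=0)\subset U$ is therefore a smooth curve along the new arcs, and hence at each point of $S$. Take the union of its irreducible components which meet $S$, and let $C$ be the normalization of the closure of this union in $X$. Then $C$ is a smooth projective curve over $k$, possibly disconnected. The arcs lift to $C$, and $z$ is the image of a divisor on $C$, which we also call $z$.

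Since $\cl(z)=0$, the degree of $z$ on each arc is even. Each arc lies on a single circle of some $C(k_v)$. Hence $z$ has even degree on every circle, and the real line bundle defined by $\OO_C(z)$ is topologically trivial on each $C(k_v)$.

\medskip

\noindent
{\bf Step 3. Moving the divisor.}
The preimage $C^0\subset C$ of $U$ is affine and contains all real points of $C$. Choose generators of the $k[C^0]$-module $H^0(C^0,\OO_C(z))$. A nowhere vanishing continuous section over $\bigsqcup_vC(k_v)$ is a combination of these generators with continuous coefficients. Approximating the coefficients by elements of $k[C^0]$, we get a section over $k$ with no real zeros. It is nonzero on every component of $C$, since each component has a real point. Its divisor on $C$ is linearly equivalent to $z$ and is supported on imaginary points of $C$.

It remains to pass to $X$. An imaginary point $Q$ of $C$ could have an image $P$ which is not imaginary. This can only happen if $k(Q)\ne k(P)$, so only at the finitely many points where $C\to X$ is not an isomorphism onto its image. Moreover, such a $P$ lies in $U$, so $Q\in C^0$. Vanishing at one of these finitely many points of $C^0$ is a proper linear condition on our section, so we can avoid it by a small perturbation. The image of the resulting divisor in $X$ is the required cycle.
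\end{proof}

\subsection{Proof of Theorem \ref{chow-thm}} \hfill

Fix $o\in X(k)$. At each real place, the number of real points of a zero-cycle is congruent to its degree modulo $2$. Hence $\cl$ maps $A_0(X)$ into the sum of the reduced homology groups. By Theorem \ref{main-thm}(i), the elements $\cl([x]-[o])$ with $x\in X(k)$ generate this sum.

Let $Q$ be an imaginary point of $X$, with residue field $L$. Since $N(s,d)$ does not depend on the field, Theorem \ref{main-thm} applies over $L$ and shows that $X(L)$ is a single class. In particular, the tautological $L$-point over $Q$ is rationally equivalent to $o$ on $X_L$. Pushing forward to $X$, we get
$$[Q]=\deg(Q)\cdot[o]\quad\text{in }\CH_0(X).$$
By Lemma \ref{moving-lem}, every $z\in\ker(\cl)$ therefore equals $\deg(z)\cdot[o]$. Thus $\cl$ is injective on $A_0(X)$.
\qed

\begin{example}
Let $X$ be a smooth hypersurface over $\Q$ whose equation is a small perturbation of
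$$\prod_{j=1}^m\left(x_1^2+\ldots+x_{n-1}^2-jx_0^2\right).$$
Then $X(\R)$ consists of $m$ nested spheres, and $X$ contains no real line. For $n\ge N(1,2m)$, the set $X(\Q)/R$ has exactly $m$ elements, and $\CH_0(X)\simeq\Z\oplus(\Z/2)^{m-1}$.
\end{example}

\begin{thebibliography}{99}

\bibitem{BEL} A.~Bertram, L.~Ein, R.~Lazarsfeld, {\it Vanishing theorems, a theorem of Severi, and the equations defining projective varieties}, J. Amer. Math. Soc. 4 (1991), 587--602.

\bibitem{Birch} B.~J.~Birch, {\it Forms in many variables}, Proc. Roy. Soc. Ser. A 265 (1962), 245--263.

\bibitem{Birch-diag} B.~J.~Birch, {\it Diagonal equations over $\mathfrak p$-adic fields}, Acta Arith. 9 (1964), 291--300.

\bibitem{Brauer} R.~Brauer, {\it A note on systems of homogeneous algebraic equations}, Bull. Amer. Math. Soc. 51 (1945), 749--755.

\bibitem{BHB} T.~D.~Browning, D.~R.~Heath-Brown, {\it Forms in many variables and differing degrees}, J. Eur. Math. Soc. 19 (2017), 357--394.

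\bibitem{CT} J.-L.~Colliot-Th\'el\`ene, {\it Vari\'et\'es presque rationnelles, leurs points rationnels et leurs d\'eg\'en\'erescences}, in {\it Arithmetic Geometry}, Lecture Notes in Math. 2009, Springer, 2011, 1--44.

\bibitem{CTI} J.-L.~Colliot-Th\'el\`ene, F.~Ischebeck, {\it L'\'equivalence rationnelle sur les cycles de dimension z\'ero des vari\'et\'es alg\'ebriques r\'eelles}, C. R. Acad. Sci. Paris 292 (1981), 723--725.

\bibitem{CTSSD} J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, P.~Swinnerton-Dyer, {\it Intersections of two quadrics and Ch\^atelet surfaces I, II}, J. Reine Angew. Math. 373 (1987), 37--107, and 374 (1987), 72--168.

\bibitem{FM} C.~Frei, M.~Madritsch, {\it Forms of differing degrees over number fields}, Mathematika 63 (2017), 92--123.

\bibitem{Gille} P.~Gille, {\it La $R$-\'equivalence sur les groupes alg\'ebriques r\'eductifs d\'efinis sur un corps global}, Publ. Math. IH\'ES 86 (1997), 199--235.

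\bibitem{KLP} D.~Kazhdan, A.~Lampert, A.~Polishchuk, {\it Schmidt rank and singularities}, arXiv:2104.10198.

\bibitem{Kollar-local} J.~Koll\'ar, {\it Rationally connected varieties over local fields}, Ann. of Math. 150 (1999), 357--367.

\bibitem{Kollar-spec} J.~Koll\'ar, {\it Specialization of zero cycles}, Publ. Res. Inst. Math. Sci. 40 (2004), 689--708.

\bibitem{KS} J.~Koll\'ar, E.~Szab\'o, {\it Rationally connected varieties over finite fields}, Duke Math. J. 120 (2003), 251--267.

\bibitem{Madore} D.~Madore, {\it \'Equivalence rationnelle sur les hypersurfaces cubiques sur les corps $p$-adiques}, Manuscripta Math. 110 (2003), 171--185.

\bibitem{Manin} Yu.~I.~Manin, {\it Cubic forms: algebra, geometry, arithmetic}, 2nd ed., North-Holland, 1986.

\bibitem{Peck} L.~G.~Peck, {\it Diophantine equations in algebraic number fields}, Amer. J. Math. 71 (1949), 387--402.

\bibitem{Skinner} C.~M.~Skinner, {\it Forms over number fields and weak approximation}, Compositio Math. 106 (1997), 11--29.

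\bibitem{Witt} E.~Witt, {\it Zerlegung reeller algebraischer Funktionen in Quadrate. Schiefk\"orper \"uber reellem Funktionenk\"orper}, J. Reine Angew. Math. 171 (1934), 4--11.

\bibitem{Wooley} T.~D.~Wooley, {\it On the local solubility of Diophantine systems}, Compositio Math. 111 (1998), 149--165.

\end{thebibliography}

\end{document}
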